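\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,esint,enumerate}
\usepackage[totalwidth=15cm,totalheight=22cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathscr H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\RM}{\mathbf{Rm}}
\DeclareMathOperator{\hes}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

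\begin{document}

\title{DC Calculus and the curvature tensor of Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the $DC$ Calculus of Perelman and of Ambrosio and Bertrand one derivative further, and define the curvature tensor of an arbitrary finite dimensional Alexandrov space as a Radon measure. This tensor has the expected lower bound, obeys Petrunin's integral estimate with a dimensional constant, and is the Lebedeva--Petrunin tensor when the space is smoothable. We also obtain the codimension two case of a conjecture of Li and Naber, and the local finiteness of the mm-curvature of Alexandrov spaces without boundary.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we study the second derivatives of the metric $g$ of an $N$-dimensional Alexandrov space $X$ with curvature bounded below by $k$. Perelman \cite{Per} showed that $g$ has bounded variation in suitable charts. Building on this, Ambrosio and Bertrand \cite{AB} constructed a covariant derivative for tensors with $BV$ components, and with it the Hessian of any $DC$ function. Their calculus stops before the curvature: the Christoffel symbols are measures, and the curvature involves both their derivatives and their products. We show that the curvature tensor nevertheless exists as a measure.

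Assume that $X$ has no boundary, and let $\Reg$ be its set of regular points. In a Perelman chart near a regular point, the curvature tensors of the mollified metrics turn out to be bounded in $L^1_{loc}$. All their weak limits have the same restriction $\RM$ to $\Reg$. The measure $\RM$ is given by an explicit formula, transforms as a tensor, and has sectional curvature at least $k$ (Theorem~\ref{thm:tensor}). If $k\geq-1$ and $\alpha$ denotes the angle defect of the tangent cone, our main estimate (Theorem~\ref{thm:global}) is
\begin{equation}\label{main}
|\RM|(B(p,R))+\int_{B(p,R)}\alpha\,d\Ha^{N-2}\leq C(N)\,R^{N-2}\qquad\text{for all }p\in X,\ R\leq1 .
\end{equation}
No lower volume bound is needed. The two measures in \eqref{main} are the regular part and the codimension two part of the curvature tensor of $X$. If $X$ is a noncollapsed limit of Riemannian manifolds with a lower sectional curvature bound, this tensor is the limit of their curvature tensors (Theorem~\ref{thm:LP}). Last, we prove that the integrated volume deficit of balls of radius $r$ is locally $O(r^2)$ (Theorem~\ref{thm:mm}).

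For smooth manifolds, \eqref{main} is due to Petrunin \cite{Pet}. Lebedeva and Petrunin \cite{LP} proved that curvature tensors converge along noncollapsing sequences of such manifolds. This defines the curvature of smoothable spaces, and they asked for an extension to all Alexandrov spaces \cite[Problem 1.6]{LP}. The results above provide one. Li recently conjectured that a locally finite curvature measure exists in general \cite[Conjecture 1.10]{Li}. He bounded the total scalar curvature by $C(N,\eta)$ when the space is smooth away from its boundary and its $\eta$-singular set. Li and Naber \cite{LN} bounded the $\Ha^{N-2}$-measure of the $\eta$-singular set by some $C(N,\eta)$, and conjectured the bound $C(N)/\eta$, also in a summable form. Since $\alpha\geq c\eta$ at almost every point of that set, \eqref{main} proves Conjectures 1.1 and 1.2 of \cite{LN} in codimension two. The $O(r^2)$ volume deficit is the local finiteness of the mm-curvature of Kapovitch, Lytchak and Petrunin, who proved it for surfaces \cite{KLP}. In all dimensions, the bound $o(r)$ was obtained in \cite{BMS}.

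A different, distributional, curvature tensor was introduced by Gigli on $RCD$ spaces \cite{G}, and the recent preprint \cite{OAI} proves that its lower bounds characterize Alexandrov spaces. That tensor is represented by a $\sigma$-finite measure which vanishes on sets of zero capacity \cite{BG}, so it misses, for instance, the cone points of a surface. We do not use these results, and we do not prove that the two tensors agree away from sets of zero capacity. Let us also point out two limits of this work. The form of the codimension two part is taken from \cite{LP} as a definition; what we prove about it is its finiteness. And we establish weak continuity of the curvature only along sequences of smooth manifolds, leaving open the case of singular approximating spaces.

Our method is to build smooth metrics whose sectional curvature is at least $k$, up to an error much smaller than the local distance to Euclidean space. A Bochner formula then absorbs this error. The use of Bochner formulas for such estimates comes from \cite{Pet,LP}. The gluing of local Euclidean models is in the spirit of \cite{FIKLN}, and the summation against a packing measure is borrowed from the analysis of neck regions in \cite{JN}.

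Section~\ref{sec:prel} collects background material. In Section~\ref{sec:flat} we linearize Toponogov's theorem, and in Section~\ref{sec:smooth} we construct the smooth metrics. The curvature tensor is defined in Section~\ref{sec:tensor} and estimated in Section~\ref{sec:global}. Section~\ref{sec:appl} treats smoothable spaces and volumes of balls. An algebraic identity is proved in the appendix.

\section{Preliminaries}\label{sec:prel}

\subsection{Strainers and $DC_0$ charts}
Throughout, $N\geq2$, $X$ has no boundary (see Remark~\ref{rem:bdry}), and $X$ is rescaled so that $|k|\leq1$. Unless otherwise stated, constants depend only on $N$, and $\Psi(t)$ denotes a function, depending only on $N$, which tends to $0$ with $t$. The Euclidean metric is $g_0$. A function is $\lambda$-concave, with $\lambda\geq0$, if $u''\leq\lambda$ along unit speed geodesics. The set $\Sing=X\setminus\Reg$ is $\Ha^{N-1}$-negligible. If $\Sigma_x$ is the space of directions at $x$, we set
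$$\alpha(x)=2\pi\bigl(1-\Ha^{N-1}(\Sigma_x)/\Ha^{N-1}(\mathbb S^{N-1})\bigr).$$

An $(m,\delta)$-\emph{strainer of size $s$} at $x$ consists of $m$ pairs $(p_i,q_i)$ of points at distance at least $s$ from $x$, with $\tilde\measuredangle p_ixq_i>\pi-\delta$ and all other comparison angles at $x$ larger than $\pi/2-\delta$. Its points can be moved towards $x$ along geodesics. We write $\hat d_p$ for the average of the distance functions $d_z$ over $z$ in a small ball around $p$, considered away from that ball. A \emph{test function} is a smooth function of finitely many $\hat d_p$. We use the following facts.
\begin{enumerate}[(F1)]
\item \cite[9.4, 12.8]{BGP}. For an $(N,\delta)$-strainer of size $s$ at $x$, the map $(d_{p_1},\dots,d_{p_N})$ is a $(1+\Psi(\delta))$-biLipschitz homeomorphism from $B(x,\delta s)$ onto an open set. A point with an $(N-1,\delta)$-strainer has an $(N,\Psi(\delta))$-strainer.
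\item \cite{OS,Per}, \cite[Theorem 7.4, Section 5]{AB}. The same holds for $(\hat d_{p_1},\dots,\hat d_{p_N})$; we call these maps $DC_0$ charts. In a $DC_0$ chart, $g$ is $BV$ and induces the distance, and $g$ and the differentials of test functions are continuous on $\Reg$. For a test function $u$, the measures $\p_i\p_ju-\Gamma_{ij}^m\p_mu$ define a tensor $\hes u$, whose trace is the weak Laplacian $\Delta u$.
\end{enumerate}

\begin{defi}[$\tau$-charts]
A $\tau$-chart is a biLipschitz homeomorphism $\Phi:U\to\Omega\subset\R^N$ between open sets, with semiconcave components, such that $\|g-g_0\|\leq1/(10N)$ a.e.\ and every point has a neighbourhood on which the essential oscillation of $g$ is at most $\tau$.
\end{defi}
We identify $U$ with $\Omega$. We fix a small dimensional constant $\tau_N$ and let $X^*\supset\Reg$ be the union of the domains of the $DC_0$ charts which are $\tau_N$-charts.

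Say that uniformly bounded functions $w_j$ converge to $w$ \emph{continuously on} $\Reg$ if $w_j(x_j)\to w(x)$ whenever $x_j\to x\in\Reg$, the $x_j$ avoiding a fixed null set. The next lemma is a variant of \cite[Proposition 3.10]{AB}.

\begin{lemma}\label{lem:weights}
Let $w_j\to w$ continuously on $\Reg$, and let the functions $\mu_j$ be bounded in $L^1_{loc}$ and converge weakly to a measure $\mu$. Then every weak limit of $w_j\mu_j$ agrees with $w\mu$ on $\Reg$.
\end{lemma}
\begin{proof}
Assume that $|\mu_j|\rightharpoonup\nu$ and $w_j\mu_j\rightharpoonup\mu'$, and fix $\eta>0$. Each $x\in\Reg$ has a neighbourhood on which $|\mu'-w(x)\mu|\leq\eta\nu$, and at the regular points of which $|w-w(x)|\leq\eta$. Countably many of these cover $\Reg$, so $|\mu'-w\mu|\leq2\eta\nu$ on $\Reg$.
\end{proof}

\subsection{Curvature of smooth metrics}
We identify a curvature tensor $R$ with the form $R(a,b)=R(a,b,b,a)$, and write $R\geq\kappa$ if $R(a,b)\geq\kappa|a\wedge b|^2$. For symmetric $2$-tensors on an open subset of $\R^N$ and constant vectors $a,b,v$, set
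\begin{align*}
Lh(a,b)&=\p_a\p_bh(a,b)-\tfrac12\p_a^2h(b,b)-\tfrac12\p_b^2h(a,a),\\
\Gamma_v(a,b)&=\tfrac12\bigl(\p_ag(v,b)+\p_bg(v,a)-\p_vg(a,b)\bigr),\\
(A\odot B)(a,b)&=\tfrac12\bigl(A(a,a)B(b,b)+B(a,a)A(b,b)\bigr)-A(a,b)B(a,b).
\end{align*}
Let $g$ be smooth. Put $\Gamma_m=\Gamma_{e_m}$, $\Gamma^m=g^{mn}\Gamma_n=-\hes x^m$ and $P_{mn}=\Gamma_m\odot\Gamma_n$. The classical expression of the curvature is
\begin{equation}\label{gauss}
\Rm(g)=Lg-g^{mn}P_{mn}.
\end{equation}
We show in the appendix that there are bilinear maps $\mathcal B_{mn},\mathcal C_{mn}$ with constant coefficients such that
\begin{equation}\label{null}
P_{mn}=\dv\mathcal B_{mn}(g-g_0,\Gamma)+\mathcal C_{mn}(g-g_0,Lg).
\end{equation}
Set $T(E)=(\tr E)g-E$. If $E,E'\geq0$, then $\la T(E),E'\ra\geq0$. Let $u,f$ be smooth, $E=\lambda g-\hes u$ and $E'=\lambda'g-\hes f$. The Ricci identity gives $\dv T(E)=\Ric(\nabla u)$. Testing it with $\varphi\nabla f$, for $\varphi$ Lipschitz with compact support, we get
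\begin{equation}\label{bochner}
\int\varphi\bigl(\la T(E),E'\ra-\Ric(\nabla u,\nabla f)\bigr)dv_g=\int\bigl(T(E)(\nabla f,\nabla\varphi)+(N-1)\lambda'\varphi\tr E\bigr)dv_g .
\end{equation}

\section{Flat charts}\label{sec:flat}

\subsection{Definition and properties of flat charts}
Let $r\beta(x,r)$ be the pointed Gromov--Hausdorff distance from $\overline B(x,r)$ to the Euclidean ball of radius $r$. If $d(x,y)+s\leq r$, then $\beta(y,s)\leq C(r/s)\beta(x,r)$. With $\Lambda$ a large dimensional constant, fixed in Lemma~\ref{lem:flat}, we set
$$\ep_r(x)=\beta(x,\Lambda r)+r^2 .$$
We write $\log_xy$ for the initial velocity of any minimizing geodesic from $x$ to $y$ parametrized on $[0,1]$.

\begin{defi}[Flat charts]\label{def:flat}
Let $\ep>0$ be small, with $|k|r^2\leq\ep$. A flat chart at $(p,r)$ with defect $\ep$ is a homeomorphism $\xi$ from a neighbourhood of $p$ onto $B(0,100r)$, with $\xi(p)=0$, such that in these coordinates
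\begin{enumerate}[(a)]
\item $\bigl|d(x,y)-|x-y|\bigr|\leq\ep|x-y|$ for all $x,y$;
\item $|\log_xy-(y-x)|\leq\ep r$ for a.e.\ $x$ and all $y$.
\end{enumerate}
\end{defi}

The point of the next lemma is that the defect is \emph{linear} in $\beta$.

\begin{lemma}\label{lem:flat}
If $\ep=\beta(p,\Lambda r/2)+r^2$ is small enough, there is a flat chart at $(p,r)$ with defect $C\ep$. This defect is at most $C'\ep_r(x)$ for all $x\in B(p,100r)$.

If $\xi,\xi'$ are flat charts at $(p,r),(p',r)$ with defect $\ep$ and $d(p,p')\leq10r$, then on $B(0,50r)$ we have $\xi'\circ\xi^{-1}=\iota\circ(\mathrm{id}+w)$, where $\iota$ is an isometry and $|w|/r+|\p w|\leq C\ep$.
\end{lemma}
\begin{proof}
Rescale so that $r=1$; then $|k|\leq\ep$. Let $\sigma$ be a $C\ep$-isometry from $B(p,\Lambda/2)$ to the Euclidean ball, with $\sigma p=0$. Fix a regular $x\in B(p,300)$. For $|w|\leq\Lambda/4$ let $v(w)=\log_xy$, where $y$ is any point with $\sigma y-\sigma x=w+O(\ep)$. By Toponogov's theorem,
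\begin{equation}\label{hinge}
\la v(w),v(w')\ra\leq\la w,w'\ra+C\ep,\qquad|v(w)|^2=|w|^2+O(\ep).
\end{equation}
Thus $v(-w)=-v(w)+O(\sqrt\ep)$, and the $v(\pm e_i)$ are $O(\sqrt\ep)$-close to plus or minus an orthonormal basis. But \eqref{hinge} also gives $\la v(w)+v(-w),v(\pm e_i)\ra\leq C\ep$, whence $v(-w)=-v(w)+O(\ep)$. So the inequality in \eqref{hinge} is an equality up to $O(\ep)$. Consequently there is a linear isometry $O_x:\R^N\to T_xX$ with
$$\log_xy=O_x(\sigma y-\sigma x)+O(\ep).$$

Let $a_i=\Lambda e_i/8$ and choose $p_i$ with $\sigma p_i=a_i+O(\ep)$. For $\Lambda$ large, (F1) applies to the $p_i$ on $B(p,300)$, and $S(w)=(|w-a_i|)_i$ is a diffeomorphism on $B(0,400)$. Put $\xi=S^{-1}\circ(d_{p_1},\dots,d_{p_N})$. This is a biLipschitz homeomorphism onto an open set, and $\xi=\sigma+O(\ep)$, so its image contains $B(0,250)$. By the first variation formula, $d\xi_x=O_x^{-1}+O(\ep)$ a.e. This gives (b) and $|g-g_0|\leq C\ep$, hence (a). It remains to translate and restrict $\xi$.

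For the second part, $\xi'\circ\xi^{-1}$ preserves distances up to $O(\ep)$, so it is $O(\ep)$-close to an isometry $\iota$. By (b) in both charts, its differential at a.e.\ $x$ maps $y-x$ to $\iota y-\iota x+O(\ep)$ for all $y\in B(x,10)$.
\end{proof}

\begin{lemma}\label{lem:concave}
Consider a flat chart at $(p,r)$ with defect $\ep$. Let $u$ be $2$-Lipschitz and $\lambda$-concave on $B(p,300r)$, with $\lambda r\leq1$.
\begin{enumerate}[\rm(a)]
\item $u-\lambda|\cdot|^2/2$ is within $C\ep r$ of a concave function.
\item If $u$ is within $\sigma r$ of an affine function $l$, then $|\p u-\p l|\leq C(\sigma+\ep+\lambda r)$ a.e.\ on $B(0,90r)$.
\item If $f$ satisfies the same assumptions as $u$ and $u+f$ is $\sigma$-Lipschitz, then $u$ is within $C(\sigma+\ep+\lambda r)r$ of an affine function.
\end{enumerate}
\end{lemma}
\begin{proof}
Concavity along geodesics and Definition~\ref{def:flat} give, for a.e.\ $x$ and all $y$,
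$$u(y)\leq u(x)+\p u(x)\cdot(y-x)+\lambda|y-x|^2/2+C\ep r .$$
Taking the infimum over $x$ gives (a), and taking $|y-x|=r$ gives (b). In (c), $u$ is close both to a concave and to a convex function. After a small vertical shift, these are separated by an affine function.
\end{proof}

\subsection{Linearization of the comparison inequality}
Fix a smooth radial mollifier $\rho\geq0$, supported in the unit ball, with $\rho(0)>0$. In a flat chart at scale $r$, we put $h=g-g_0$ and denote convolution with $\rho_r$ by a tilde.

\begin{prop}\label{prop:linear}
For every $\eta>0$ there is $C(\eta)$ such that, in any flat chart at $(p,r)$ whose defect $\ep$ is small enough in terms of $\eta$,
\begin{enumerate}[\rm(a)]
\item $L\tilde h\geq k-\eta\ep/r^2$ on $B(0,50r)$;
\item $\displaystyle\beta(p,r)\leq C(\eta)\,r^2\Bigl(\fint_{B(0,5r)}|L\tilde h|+|k|\Bigr)+\eta\ep$.
\end{enumerate}
\end{prop}
\begin{proof}
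Take $r=1$ and a sequence of charts with $\ep_i\to0$. Put $\psi_i(x,y)=\frac12(d_i(x,y)^2-|x-y|^2)$. Then $|h_i|\leq C\ep_i$, $|\psi_i|\leq2\ep_i|x-y|^2$, and $\psi_i$ is $C\ep_i$-Lipschitz by Definition~\ref{def:flat}(b). Along a subsequence, $h_i/\ep_i\to h$ weakly$^*$ in $L^\infty$, $\psi_i/\ep_i\to\psi$ uniformly, and $k_i/\ep_i\to\kappa$. In particular $\tilde h_i/\ep_i\to\tilde h$ smoothly. The equation $|\nabla d_y|=1$ becomes in the limit
$$(x-y)\cdot\p_x\psi-\psi=\tfrac12h_x(x-y,x-y).$$
The mollifications $h^s=h*\rho_s$ and $\psi^s(x,y)=\int\psi(x+z,y+z)\rho_s(z)\,dz$ satisfy the same equation, and $|\psi^s|\leq2|x-y|^2$. Integrating along rays,
\begin{equation}\label{xray}
\psi^s(x,y)=\frac12\int_0^1h^s_{y+t(x-y)}(x-y,x-y)\,dt .
\end{equation}

(a) Let $z$ be regular and let $x_1,\dots,x_4$ be the points $z\pm a$, $z\pm b$. As in \cite{LS}, we expand $|\sum_j\log_zx_j|^2\geq0$ and replace angles by comparison angles. In the model plane, $d(\exp v,\exp w)^2=|v-w|^2-\frac k3|v\wedge w|^2+O(k^2)$. The Euclidean terms cancel, and after dividing by $\ep_i$ we get in the limit
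$$\sum_{j,l=1}^4\bigl(\psi(z,x_j)+\psi(z,x_l)-\psi(x_j,x_l)\bigr)\geq\tfrac43\kappa|a\wedge b|^2 .$$
By continuity this holds for all $z$, so it holds for $\psi^s$ too. Replace $(a,b)$ by $(ta,tb)$. By \eqref{xray} and Taylor's formula, the left side for $\psi^s$ is $\frac43t^4Lh^s(a,b)+O(t^5)$. Hence $Lh\geq\kappa$ in the sense of distributions, and $L\tilde h\geq\kappa$. So (a) cannot fail along the sequence.

(b) Suppose that (b) fails for the $i$-th chart with constant $i$. Since $\beta(p_i,1)\leq C\ep_i$, we get $\kappa=0$ and $L\tilde h=0$ on $B(0,5)$. As $Lh\geq0$, it follows that $Lh=0$ there. By Saint-Venant's theorem, $h^s=\p w+\p w^T$ on $B(0,4)$ for a smooth vector field $w$. Then \eqref{xray} reads $\psi^s(x,y)=\la w(x)-w(y),x-y\ra$. Therefore the embeddings $\sigma_i=\mathrm{id}+\ep_iw$ of $B(0,3)$ satisfy, uniformly,
$$|\sigma_ix-\sigma_iy|-d_i(x,y)=\ep_i\,\frac{\psi^s(x,y)-\psi(x,y)}{|x-y|}+o(\ep_i).$$
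The quotient tends to $0$ uniformly as $s\to0$. So $\beta(p_i,1)=o(\ep_i)$, a contradiction.
\end{proof}

\section{Smoothing of the metric}\label{sec:smooth}

\subsection{The metrics $g_r$}
Let $\Phi:U\to\Omega$ be a $\tau$-chart with $\tau\leq\tau_N$ and $\lambda_0$-concave components. We work on a compact subset of $U$, with $r$ small. Let $\omega_r(x)$ be the sum of $(1+\lambda_0)r$ and of the essential oscillation of $g$ on $B(x,2\Lambda r)$. Then $\ep_r\leq C\omega_r\leq2C\tau$. In a $DC_0$ chart, $\omega_r\to0$ continuously on $\Reg$.

\begin{prop}\label{prop:smooth}
There are smooth metrics $g_r$, and smooth approximations $u_r$ of each Lipschitz function $u$, such that $(\Phi^m)_r=x^m$ and the following holds.
\begin{enumerate}[\rm(a)]
\item Let $\xi$ be a flat chart at $(x,r)$ with defect $\ep\geq\ep_r(x)$. As tensors on $X$, a.e.\ on $\xi^{-1}(B(0,5r))$,
$$|\Rm(g_r)-L\tilde h|\leq C(\omega_r(x)+\ep)\,\ep/r^2 .$$
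\item $|g_r-g|\leq C\omega_r$ a.e., $|\Rm(g_r)|\leq C\ep_r/r^2$, and $\Rm(g_r)\geq k-\Psi(\omega_r)\ep_r/r^2$.
\item If $u$ is $2$-Lipschitz and $\lambda$-concave, then $\hes_{g_r}u_r\leq(\lambda+b_r)g_r$, where $b_r=C\ep_r/r$. If moreover $u$ is a component of $\Phi$, or $u+f$ is $\tau$-Lipschitz for some semiconcave $f$, then $|\p u_r-\p u|+r|\hes_{g_r}u_r|\leq C\tau$ a.e.
\item In a $DC_0$ chart, $\p u_r\to\p u$ continuously on $\Reg$ for each test function $u$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi$ be as in (a), put $\omega=\omega_r(x)+\ep$, and rescale so that $r=1$. For a suitable constant metric on $\Omega$, the map $F=\Phi\circ\xi^{-1}$ preserves distances up to $O(\omega)$, so it is $O(\omega)$-close to an affine map. By Lemma~\ref{lem:concave}(b), $\p F=A+O(\omega)$ a.e.\ on $B(0,90)$, where $A$ is constant and $\|A^{\pm1}\|\leq2$. Thus $\tilde F$ is a diffeomorphism on $B(0,80)$, and $\p\tilde F=A+O(\omega)$ in $C^4$. Set
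$$g_\xi=\tilde F_*(g_0+\tilde h),\qquad u_\xi=\tilde u\circ\tilde F^{-1}.$$
Let $\xi'$ be another flat chart, with defect $O(\ep)$ and centre within distance $10$ of $x$. We claim that, for $2$-Lipschitz $u$,
\begin{equation}\label{compat}
g_{\xi'}=g_\xi+O(\omega\ep),\qquad u_{\xi'}=u_\xi+O(\ep)\qquad\text{in }C^2(B(\Phi(x),7)).
\end{equation}
As $\rho$ is radial, we may assume that $\iota=\mathrm{id}$ in Lemma~\ref{lem:flat}. From $F=F'\circ(\mathrm{id}+w)$ and $g_0+h=(\mathrm{id}+w)^*(g_0+h')$ we get
$$F=F'+Aw+O(\omega\ep),\qquad h=h'\circ(\mathrm{id}+w)+\p w+\p w^T+O(\ep^2).$$
By a change of variables, the mollification of $h'\circ(\mathrm{id}+w)$ is $\tilde h'+O(\ep^2)$. Hence, in $C^3$,
$$\tilde F=\tilde F'\circ(\mathrm{id}+\tilde w)+O(\omega\ep),\qquad g_0+\tilde h=(\mathrm{id}+\tilde w)^*(g_0+\tilde h')+O(\ep^2).$$
This gives the first estimate in \eqref{compat}. The second holds because the two mollifications of $u$, like those of $\Phi$, differ by $O(\ep)$ in $C^3$.

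Now take a maximal $r$-separated set of points $q\in\Omega$, the charts $\xi_q$ at $(q,r)$ given by Lemma~\ref{lem:flat}, and a partition of unity $\zeta_q$ subordinate to the balls $B(q,3r)$, with $|\p^l\zeta_q|\leq Cr^{-l}$ for $l\leq2$. Put $g_r=\sum\zeta_qg_{\xi_q}$ and $u_r=\sum\zeta_qu_{\xi_q}$. Then \eqref{compat} holds with $g_r,u_r$ in place of $g_{\xi'},u_{\xi'}$.

At scale $r=1$ we have $\Rm(g_0+\tilde h)=L\tilde h+O(\ep^2)$ and $\tilde h=O(\ep)$ in $C^3$, while $\tilde F-F$ and $\p\tilde F-\p F$ are $O(\omega)$. This proves (a), and (b) follows from Proposition~\ref{prop:linear}(a). By Lemma~\ref{lem:concave}(a), $\p^2\tilde u\leq\lambda g_0+C\ep/r$, which gives the first part of (c). In the second part, Lemma~\ref{lem:concave}(b),(c) show that $\p u$ is $O(\tau)$-close to a constant in the flat chart. In (d), near a regular point, it is $o(1)$-close to a constant. In both cases this property passes to $\tilde u$, and then to $u_r$.
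\end{proof}

If $u$ is as in the first part of (c) and $E=\lambda g_r-\hes u_r$, then for $\chi$ Lipschitz with compact support,
\begin{equation}\label{trace}
|E|\leq\tr E+2Nb_r,\qquad\int\chi\tr E\,dv_{g_r}=\int\bigl(N\lambda\chi+\la\nabla\chi,\nabla u_r\ra\bigr)dv_{g_r}.
\end{equation}

\subsection{Integration by parts and the local estimate}
We say that $2$-Lipschitz functions $u_j,f_j$, $1\leq j\leq N-1$, form a $(c,\tau)$-\emph{system} if $u_j$ is $\lambda_j$-concave, $f_j$ is $\lambda'$-concave, and
$$|\nabla u_j+\nabla f_j|\leq\tau,\qquad\det(\la\nabla u_i,\nabla u_j\ra)\geq c\qquad\text{a.e.}$$
Near a point with an $(N-1,\delta)$-strainer, $\hat d_{p_j},\hat d_{q_j}$ form a $(\frac12,\Psi(\delta))$-system.

\begin{lemma}\label{lem:key}
For each $c>0$ there are $\tau(c)>0$ and $C_0=C_0(c)$ with the following property. Consider a $(c,\tau)$-system in a $\tau$-chart, with $\tau\leq\tau(c)$. Let $\chi\geq0$ be Lipschitz, let $K$ be a compact neighbourhood of its support in the chart, and put $\varphi=\chi^2$, $E_j=\lambda_jg_r-\hes u_{j,r}$ and
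$$I(r)=\frac1{r^2}\int\varphi\,\beta(\cdot,r)\,d\Ha^N,\qquad J(r)=\sum_j\int\bigl(T(E_j)(\nabla f_{j,r},\nabla\varphi)+(N-1)\lambda'\varphi\tr E_j\bigr)dv_{g_r}.$$
Then, for small $r$,
$$I(r)\leq\tfrac12I(\Lambda r)+C_0J(r)+C_0\int\varphi\,d\Ha^N+C_0\Lip(\chi)^2\int_K\ep_r\,d\Ha^N .$$
\end{lemma}
\begin{proof}
Constants, and $\Psi$, may depend on $c$. Let $E_j'=\lambda'g_r-\hes f_{j,r}$. By Proposition~\ref{prop:smooth}(c), $E_j$ and $E'_j$ are at least $-b_rg_r$ and have norm at most $C\tau/r$. Hence $\la T(E_j),E_j'\ra\geq-C\tau\ep_r/r^2$.

If a curvature tensor $R$ satisfies $R\geq0$, the trace of its Ricci tensor on any hyperplane is at least half of its scalar curvature, and so controls $|R|$. We apply this to $\Rm(g_r)$ plus a tensor of constant curvature $1+\Psi(\tau)\ep_r/r^2$, and to the span of the $\nabla u_{j,r}$. Since $\nabla f_{j,r}=-\nabla u_{j,r}+O(\tau)$, we get
$$|\Rm(g_r)|\leq C\sum_j\bigl(\la T(E_j),E_j'\ra-\Ric(\nabla u_{j,r},\nabla f_{j,r})\bigr)+C+\Psi(\tau)\ep_r/r^2 .$$
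By \eqref{bochner},
\begin{equation}\label{rmJ}
\int\varphi|\Rm(g_r)|\,dv_{g_r}\leq CJ(r)+\int\varphi\bigl(C+\Psi(\tau)\ep_r/r^2\bigr)d\Ha^N .
\end{equation}
On the other hand, Propositions~\ref{prop:linear}(b) and \ref{prop:smooth}(a) give, for $\tau$ small in terms of $\eta$,
$$\frac{\beta(x,r)}{r^2}\leq C(\eta)\Bigl(\fint_{B(x,6r)}|\Rm(g_r)|+1\Bigr)+\bigl(C\eta+C(\eta)\tau\bigr)\frac{\ep_r(x)}{r^2}.$$
Multiply by $\varphi(x)$ and integrate, using $\varphi(x)\leq2\varphi(y)+C\Lip(\chi)^2r^2$ for $y\in B(x,6r)$ and $r^2|\Rm(g_r)|\leq C\ep_r$. Then insert \eqref{rmJ} and the identity $r^{-2}\int\varphi\ep_r=\Lambda^2I(\Lambda r)+\int\varphi$. Choosing first $\eta$ and then $\tau$ small gives the result.
\end{proof}

\begin{cor}\label{cor:local}
The functions $\ep_r/r^2$, $r\leq1$, are bounded in $L^1_{loc}(X^*)$.
\end{cor}
\begin{proof}
Each point of $X^*$ has an $(N,\Psi(\tau_N))$-strainer, so Lemma~\ref{lem:key} applies near it with $c=\frac12$. Let the constants depend on $\chi$ and on the concavity constants. Since $|\nabla\varphi|\leq C\chi$, \eqref{trace} gives $J(r)\leq C+C\int\chi\ep_r/r$. Also $\chi/r\leq\eta\varphi/r^2+1/\eta$ for every $\eta>0$. Hence $I(r)\leq\frac34I(\Lambda r)+C$ for $r\leq r_0$, and we iterate. The bound depends only on $N$, $\chi$, the concavity constants and $r_0$.
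\end{proof}

We fix once and for all a sequence $r_j\to0$ along which
$$r_j^{-2}\ep_{r_j}\Ha^N\rightharpoonup\mm\qquad\text{on }X^*.$$
Note that $\mm\geq\Ha^N$, and that $b_r\to0$ in $L^1_{loc}$. So, by \eqref{trace}, $\hes u_r$ is bounded in $L^1_{loc}$ for semiconcave $u$, and every weak limit of $|\hes u_r|$ gives mass $O(s^{N-1})$ to balls of radius $s$. Such a limit vanishes on $\Sing$. This applies in particular to $\Gamma^m(g_r)=-\hes x^m$. In a $DC_0$ chart, Lemma~\ref{lem:weights} then yields
\begin{equation}\label{hessconv}
\hes_{g_r}u_r\rightharpoonup\hes u\leq\lambda g\qquad\text{for every $\lambda$-concave test function }u.
\end{equation}

The next estimate is no longer confined to one chart, so it applies in collapsed regions.

\begin{prop}\label{prop:bochner}
Let $B(x,2s)\subset X^*$ be covered by $DC_0$ charts which are $\tau(c)$-charts. Let the test functions $u_j,f_j$ form a $(c,\tau(c))$-system on it, with $\lambda'\leq1/s$. Then
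$$\mm(B(x,s))\leq\frac{C(c)}s\sum_j(N\lambda_j\Ha^N-\Delta u_j)\bigl(\overline B(x,\tfrac32s)\bigr)+C(c)\,\Ha^N(B(x,2s)).$$
\end{prop}
\begin{proof}
Take a test function $\chi$ equal to $1$ on $B(x,s)$ and supported in $B(x,\frac32s)$, with $0\leq\chi\leq1$ and $\Lip(\chi)\leq C/s$. Write $\varphi=\chi^2=\sum\chi_i^2$ with finitely many test functions $\chi_i\geq0$, each supported in a chart, and apply Lemma~\ref{lem:key} to each of them. By \eqref{hessconv} and Lemma~\ref{lem:weights}, the corresponding $J_i(r)$ converges to the same expression formed with $g$, $f_j$ and $E_j=\lambda_jg-\hes u_j\geq0$. By (F2), this limit does not depend on the chart, and it is linear in $\chi_i^2$. Hence
$$\lim_{r\to0}\sum_iJ_i(r)\leq\frac Cs\sum_j(\tr E_j)\bigl(\overline B(x,\tfrac32s)\bigr),\qquad\tr E_j=N\lambda_j\Ha^N-\Delta u_j .$$
Sum the inequalities over $i$ and take the upper limit as $r\to0$. The term $\frac12\limsup I$ is finite by Corollary~\ref{cor:local}, so it can be absorbed. Finally, $\mm(B(x,s))\leq\Lambda^2\limsup I+\int\varphi$.
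\end{proof}

\begin{lemma}\label{lem:angle}
$\alpha\Ha^{N-2}\leq C\mm$ on $X^*$.
\end{lemma}
\begin{proof}
Volume comparison in a flat chart gives $\alpha(y)\leq C\ep_r(x)$ whenever $d(x,y)<r$. Let $K$ be a compact subset of an open set $V\Subset X^*$. For small $r$, the $r$-neighbourhood of $K\cap\{\alpha>t\}$ lies in $V\cap\{C\ep_r>t\}$. Covering by balls, we get
$$\Ha^{N-2}(K\cap\{\alpha>t\})\leq C\liminf_jr_j^{-2}\Ha^N(V\cap\{C\ep_{r_j}>t\}).$$
Integrating in $t$, Fatou's lemma gives $\int_K\alpha\,d\Ha^{N-2}\leq C\mm(\overline V)$.
\end{proof}

\section{The curvature tensor}\label{sec:tensor}

In this section, we work in a $DC_0$ chart which is a $\tau_N$-chart.

\subsection{Limits of curvature tensors}
The measure $\Gamma(g)$ vanishes on $\Sing$, so the distributions
$$\mathcal D_{mn}=\dv\mathcal B_{mn}(g-g_0,\Gamma(g))$$
are well defined. Consider smooth metrics $g_j$, uniformly equivalent to $g_0$, which converge to $g$ continuously on $\Reg$. We call the sequence \emph{admissible} if $\Gamma(g_j)$, $P(g_j)$ and $\Rm(g_j)$ are bounded in $L^1_{loc}$ and all weak limits of $|\Gamma(g_j)|$ vanish on $\Sing$.

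\begin{lemma}\label{lem:unique}
If $(g_j)$ is admissible, then $Lg$ and $\mathcal D_{mn}$ are Radon measures, and every weak limit of $\Rm(g_j)$ agrees on $\Reg$ with
\begin{equation}\label{formula}
\RM:=\mathbf 1_{\Reg}\Bigl(Lg-g^{mn}\bigl(\mathcal D_{mn}+\mathcal C_{mn}(g-g_0,Lg)\bigr)\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{gauss}, $Lg_j$ is bounded in $L^1_{loc}$, and it converges to $Lg$ by linearity. By \eqref{null}, $\dv\mathcal B_{mn}(g_j-g_0,\Gamma(g_j))$ is bounded in $L^1_{loc}$ as well. It converges to $\mathcal D_{mn}$ by Lemma~\ref{lem:weights}, because no part of $|\Gamma(g_j)|$ concentrates on $\Sing$. Insert \eqref{null} in \eqref{gauss} and apply Lemma~\ref{lem:weights} again.
\end{proof}

\begin{lemma}\label{lem:adm}
Let $g_j\to g$ as above, with $\Gamma^m(g_j)\geq-(\lambda+b_j)g_j$ for all $m$, where $0\leq b_j\to0$ in $L^1_{loc}$. If $\Rm(g_j)$ and $b_j(|\Gamma(g_j)|+b_j)$ are bounded in $L^1_{loc}$, then $(g_j)$ is admissible.
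\end{lemma}
\begin{proof}
The conditions on $\Gamma(g_j)$ follow from \eqref{trace} as before. The tensors $A^m=(\lambda+b_j)g_j+\Gamma^m$ are nonnegative. With $A=\sum A^m$, we have on every orthonormal pair of vectors
$$0\leq A^m\odot A^n\leq A\odot A\leq\la T(A),A\ra.$$
Hence, with $E=N\lambda g_j-\hes\sum_mx^m$,
\begin{equation}\label{Pbound}
|P(g_j)|\leq C\la T(E),E\ra+C(\lambda+b_j)(|\Gamma(g_j)|+\lambda+b_j).
\end{equation}
By \eqref{bochner} with $u=f=\sum x^m$, the integral of $\varphi\la T(E),E\ra$ is bounded.
\end{proof}

\subsection{Definition and properties of the curvature tensor}

\begin{thm}\label{thm:tensor}
The measure $\RM$ in \eqref{formula} is well defined and has the following properties.
\begin{enumerate}[\rm(a)]
\item The curvature tensors of the mollified metrics $g*\rho_s$ are bounded in $L^1_{loc}$, and all their weak limits as $s\to0$ agree with $\RM$ on $\Reg$.
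\item Under a change of chart, $\RM$ transforms as a covariant $4$-tensor with measure components, as in \cite{AB}. This makes sense because transition maps are $C^1$ on $\Reg$.
\item For all $a,b\in\R^N$, we have $\RM(a,b)\geq k|a\wedge b|_g^2\,dx$. Moreover $|\RM|\leq C\mm$.
\item On an open set isometric to a smooth Riemannian manifold, $\RM$ is the usual curvature tensor.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prop:smooth}, $|\Rm(g_r)|$ and $b_r(|\Gamma(g_r)|+b_r)$ are at most $C\ep_r/r^2$. So $(g_{r_j})$ is admissible by Corollary~\ref{cor:local} and Lemma~\ref{lem:adm}, and Lemma~\ref{lem:unique} applies.

Since $\omega_r\to0$ continuously on $\Reg$, Lemma~\ref{lem:weights} shows that weak limits of $\Psi(\omega_r)\ep_r/r^2$ vanish on $\Reg$. Thus (c) follows from Proposition~\ref{prop:smooth}(b). Let $g_r'$ and $\omega'_r$ come from a second chart. By Proposition~\ref{prop:smooth}(a), $\Rm(g_r)$ and $\Rm(g_r')$ differ a.e., as tensors on $X$, by at most $\Psi(\omega_r+\omega'_r)\ep_r/r^2$, the oscillations being taken on slightly larger balls. With Lemma~\ref{lem:weights}, this gives (b).

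On a smooth manifold, normal coordinates are flat charts with defect $O(r^2)$, and $L\tilde h$ is the curvature up to $o(1)$. By Proposition~\ref{prop:smooth}(a), $\Rm(g_r)$ converges locally uniformly to the curvature. This is (d).

It remains to prove that the mollified metrics are admissible. Here the constants are local. The conditions on $\Gamma(g*\rho_s)=\Gamma(g)*\rho_s$ are clear, and $L(g*\rho_s)$ is bounded in $L^1_{loc}$ since $Lg$ is a measure. Let $v$ be a unit vector with all $v_m>1/(2\sqrt N)$. Then $g_r(v,e_m)\geq0$, so
$$\Gamma_v(g_r)=\sum_mg_r(v,e_m)\Gamma^m(g_r)\geq-C(1+b_r)g_0 .$$
Hence $\Gamma_v\geq-Cg_0$ for $g$, and for $g*\rho_s$ too. For the latter metric and unit vectors $a,b$, it follows that $(\Gamma_v\odot\Gamma_v)(a,b)\geq-C(1+|\Gamma|)$. By \eqref{null}, the integral of this function against a fixed cutoff is bounded, so the function is bounded in $L^1_{loc}$. Polarizing in $v$ bounds $P$, and then \eqref{gauss} bounds $\Rm(g*\rho_s)$.
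\end{proof}

As in \cite{AB}, we multiply the components by $\sqrt{\det g}$ to regard $\RM$ and its norm $|\RM|$ as measures on $X$, concentrated on $\Reg$. Let $X'$ be the set of singular points whose tangent cone splits off $\R^{N-2}$. It is countably $(N-2)$-rectifiable \cite{LN}, and $\Ha^{N-2}(\Sing\setminus X')=0$ \cite{BGP}. We use the dual form of the curvature from \cite{LP}, which determines the tensor by polarization.

\begin{defi}[Curvature tensor of $X$]\label{def:curv}
For an array $f=(f_1,\dots,f_{N-2})$ of test functions, write $*(\nabla f_1\wedge\dots\wedge\nabla f_{N-2})=a\wedge b$ on $\Reg$, and set
$$\mathfrak q(f)=\RM(a,b)+\mathbf 1_{X'}\,\alpha\,\bigl(\mathrm{jac}\,f|_{X'}\bigr)^2\,\Ha^{N-2}.$$
\end{defi}
The next section shows that $\mathfrak q(f)$ is a Radon measure on the whole of $X$.

\section{The integral estimate}\label{sec:global}

Fix a small $\delta=\delta(N)$, and let $X^\circ$ be the open set of points with an $(N-1,\delta)$-strainer. By (F1), $\Reg\subset X^\circ\subset X^*$.

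\begin{thm}\label{thm:global}
For every $p\in X$ we have $\mm(X^\circ\cap B(p,1))\leq C(N)$. Moreover, \eqref{main} holds.
\end{thm}

\begin{remark}\label{rem:bdry}
If $X$ has boundary, we apply the results to its double. The definition of $\RM$ is local, so Theorem~\ref{thm:tensor} and \eqref{main} still hold, with $\alpha$ computed in the double.
\end{remark}

We use two results of Li and Naber. A ball which almost splits off $\R^{N-1}$ has a strainer of comparable size at its centre, so their Theorem 1.3 and Lemma 2.2 in \cite{LN} give the following.
\begin{enumerate}[(LN1)]
\item For each $\delta>0$ there is $\gamma(\delta)\in(0,1)$ with this property. Let the disjoint balls $B(z_l,R_l)$ have centres in a ball of radius $s\leq2$, with $R_l\leq\min(s,1)$. If no $z_l$ has an $(N-1,\delta)$-strainer of size $\gamma(\delta)R_l$, then $\sum R_l^{N-2}\leq C(\delta)s^{N-2}$.
\item Call $(y,R)$ \emph{$\eta$-conical} if the pointed ball $B(y,R/\eta)$ is $\eta R$-close to a ball about the vertex of a metric cone. For each $y$, this holds for all but $C(\eta)$ dyadic values $R\leq\eta$.
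\end{enumerate}
By (LN1), $\Ha^{N-2}(B(p,1)\setminus X^\circ)\leq C$. So the first assertion of the theorem implies \eqref{main} for $R=1$, by Theorem~\ref{thm:tensor}(c) and Lemma~\ref{lem:angle}. The case $R<1$ follows by scaling. We now prove the first assertion.

\subsection{A covering and a packing measure}
Let $\ell(x)$ be the supremum of the $r\leq1$ such that every point of $B(x,r)$ has an $(N-1,\delta)$-strainer of size $r$, and $0$ if there is none. This function is $1$-Lipschitz and $\{\ell>0\}=X^\circ$. Cover $X^\circ\cap B(p,1)$ by balls $B_i=B(x_i,r_i)$, centred in this set, with $r_i=\ell(x_i)/100$ and the balls $B(x_i,r_i/5)$ disjoint. The balls $B(x_i,2r_i)$ split into $C$ families of disjoint balls.

Apply Proposition~\ref{prop:bochner} on balls of radius $\delta r_i$ to the system given by a strainer. Since $\delta$ is small, we get
\begin{equation}\label{basic}
\mm(B_i)\leq Cr_i^{N-2}.
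\end{equation}
The sum of the right sides diverges near a singularity of codimension two, so \eqref{basic} must be improved.

Let $\eta$ be a small dyadic number, fixed in Lemma~\ref{lem:neck}. Let $R_i$ be the dyadic number with $200r_i\leq\gamma(\delta)R_i<400r_i$. At most $C(\eta)$ balls have $R_i>\eta$. So it suffices to bound $\sum\mm(B_i)$ over an arbitrary finite family with $R_i\leq\eta$. For each $i$ in it, there is $z_i\in B(x_i,200r_i)$ with no $(N-1,\delta)$-strainer of size $\gamma(\delta)R_i$.

Go through the family in order of increasing $R_i$. \emph{Select} $i$ if the sum of $R_l^{N-2}$, over the previously selected $l$ with $z_l\in B(z_i,3R_i)$, is less than $R_i^{N-2}$. Let $\mu$ have an atom of mass $R_l^{N-2}$ at $z_l$ for each selected $l$. We claim that, for $s\leq2$,
\begin{equation}\label{frost}
\sum\bigl\{R_l^{N-2}:\ l\text{ selected},\ R_l\leq s,\ z_l\in B(y,s)\bigr\}\leq Cs^{N-2}.
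\end{equation}
Indeed, go through the balls $B(z_l,R_l)$ of this sum in reverse order, keeping those disjoint from the ones already kept. Each discarded ball meets a kept ball $B(z_i,R_i)$ which was selected later. By the selection rule, the discarded balls attached to $i$ weigh less than $R_i^{N-2}$ in total. So (LN1) gives \eqref{frost}. In particular $\mu(X)\leq C$.

We distinguish three types of indices.
\begin{enumerate}[(I)]
\item $\overline B_i$ contains a point with no $(N-1,\delta/2)$-strainer of size $\gamma(\delta/2)r_i$. By (LN1), the sum of $r_i^{N-2}$ over these $i$ is at most $C$.
\item $z_l\in B(z_i,3R_i)$ for some selected $l$ with $\eta R_i\leq R_l\leq R_i$. Each $l$ serves at most $C(\eta)$ indices $i$. So the sum of $r_i^{N-2}$ over these $i$ is at most $C(\eta)\mu(X)$.
\item All other indices. Let $\mu_i$ be the part of $\mu$ made of the atoms with $z_l\in B(z_i,3R_i)$ and $R_l<\eta R_i$. Since $i$ is not selected, and by \eqref{frost},
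\begin{equation}\label{mui}
\mu_i(X)\geq R_i^{N-2},\qquad\mu_i(B(y,s))\leq Cs^{N-2}\quad\text{for }s\geq\eta R_i .
\end{equation}
\end{enumerate}
By \eqref{basic}, only type (III) remains to be treated.

\subsection{The estimate on necks}
By Laplacian comparison \cite{Pet2}, $\nu_y=N(1+d_y^2)\Ha^N-\Delta(d_y^2/2)$ is a nonnegative measure. Set
$$\Theta(y,R)=R^2+\mathbf 1_{\{(y,R)\text{ is not $\eta$-conical}\}}+R^{-N}\nu_y\bigl(B(y,R/\eta)\setminus B(y,\eta R)\bigr).$$
For $\zeta$ Lipschitz with compact support in $(0,\infty)$, integration by parts gives
$$\int\zeta(d_y)d_y^{-N}d\nu_y=\int\bigl(\zeta'(d_y)d_y^{1-N}+N\zeta(d_y)d_y^{2-N}\bigr)d\Ha^N .$$
Take $\zeta=1$ on $[2s,1]$, supported in $[s,2]$, and let $s\to0$. By Bishop's inequality, the integral of $d_y^{-N}$ against $\nu_y$ over $B(y,1)\setminus\{y\}$ is at most $C$. Together with (LN2), this yields
\begin{equation}\label{sumtheta}
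\sum_{R\leq\eta\text{ dyadic}}\Theta(y,R)\leq C(\eta).
\end{equation}

\begin{lemma}\label{lem:neck}
There is $\eta=\eta(N)$ such that $\mm(B_i)\leq\eta^{-1}\int\Theta(y,R_i)\,d\mu_i(y)$ for all $i$ of type {\rm(III)}.
\end{lemma}
\begin{proof}
Suppose that this fails along a sequence of spaces and balls with $\eta\to0$. We drop the index $i$ from $B_i,z_i,R_i$. Let
$$G=\{y\in\operatorname{supp}\mu_i:\ \Theta(y,R)\leq2\eta R^{2-N}\mm(B)\}.$$
By Chebyshev's inequality and \eqref{mui}, $\mu_i(G)\geq R^{N-2}/2$. By \eqref{basic}, $\Theta\leq C\eta<1$ on $G$, so $(y,R)$ is $\eta$-conical for $y\in G$.

Rescale by $1/R$ and pass to a subsequence. The spaces, pointed at $z$, converge to a nonnegatively curved space $Y$, possibly of lower dimension. The balls converge to a closed ball $B_\infty$. The measures $R^{2-N}\mathbf 1_G\mu_i$ converge to a measure $\mu_\infty\neq0$ with $\mu_\infty(B(y,s))\leq Cs^{N-2}$ for all $y$ and $s$.

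The space $Y$ is a cone with vertex at each point of $\operatorname{supp}\mu_\infty$. By the splitting theorem, the vertices of $Y$ form a Euclidean factor. The growth bound on $\mu_\infty$ shows that its support contains $N-1$ affinely independent vertices $y_1,\dots,y_{N-1}$. Write $Y=\R^{N-2}\times Z$, with $Z$ a cone of vertex $o$ and $y_j=(t_j,o)$.

No vertex of $Y$ has an $(N-1,\delta)$-strainer. Otherwise, dilating it would give such strainers of arbitrarily large size at the limit of the points $z$. They would lift to the sequence, against the choice of $z$. On the other hand, our balls are not of type (I), so every point of $B_\infty$ has an $(N-1,\delta)$-strainer. Hence $B_\infty$ does not meet $\R^{N-2}\times\{o\}$.

Let $x=(t,v)\in B_\infty$. The geodesic from $y_j$ to $x$ extends to a point $y_j'$ beyond $x$, and its direction at $x$ is that of $(t-t_j,|v|)\in\R^{N-1}$. These $N-1$ directions are independent. By compactness, their Gram determinant is at least $2c>0$ on $B_\infty$. Moreover, the directions of $\R^{N-2}$ and the radial one give $(N-1,\delta')$-strainers at $x$ for every $\delta'>0$.

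Lift $x$ and $y_j'$ to the sequence, and lift $y_j$ to points of $G$. Angles between almost extendable geodesics are continuous under convergence \cite{BGP}. Therefore, for $s>0$ small and far enough along the sequence, the functions
$$u_j=\hat d_{y_j}^{\,2}/(2d(x,y_j)),\qquad f_j=\hat d_{y_j'}$$
form a $(c,\tau(c))$-system on $B(x,2sR)$ in the original scale, with $\lambda_j=(1+CR^2)/d(x,y_j)$ and $\lambda'\leq1/(sR)$. By (F1) and (F2), this ball is covered by $DC_0$ charts which are $\tau(c)$-charts. Apply Proposition~\ref{prop:bochner} and let the averaging radius in $\hat d_{y_j}$ tend to $0$. We get
$$\mm(B(x,sR))\leq C'R^{N-2}\sum_j\Theta(y_j,R),$$
with $C'$ constant along the sequence. Finitely many balls $B(x,s)$ cover $B_\infty$. By the definition of $G$, we conclude that $\mm(B)\leq C''\eta\,\mm(B)$. This is absurd, since $0<\mm(B)<\infty$ and $\eta\to0$.
\end{proof}

For given $y$ and $R$, at most $C$ indices $i$ have $R_i=R$ and $y\in B(z_i,3R_i)$. So Lemma~\ref{lem:neck} and \eqref{sumtheta} give
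$$\sum_{i\text{ of type (III)}}\mm(B_i)\leq C\eta^{-1}\int\sum_R\Theta(y,R)\,d\mu(y)\leq C .$$
The proof of Theorem~\ref{thm:global} is complete.\qed

\section{Applications}\label{sec:appl}

\subsection{Smoothable Alexandrov spaces}

\begin{thm}\label{thm:LP}
Let complete $N$-dimensional Riemannian manifolds $M_j$ with sectional curvature at least $k$ converge to $X$. Let $f$ be an array of $N-2$ test functions, and let $f^j$ be its lift to $M_j$, obtained by lifting the centres of the averaging balls. Then the curvature measures $\mathfrak q(f^j)$ of $M_j$ converge weakly to the measure $\mathfrak q(f)$ of Definition~\ref{def:curv}.
\end{thm}
\begin{proof}
By \cite[Main theorem, Section 3, Proposition 4.2]{LP}, the limit exists and its restriction to $\Sing$ is the second term in Definition~\ref{def:curv}. We have to identify it on $\Reg$.

Near a regular point, take a $DC_0$ chart $\Phi$ given by a sufficiently good strainer, and lift both to $M_j$. For large $j$, we obtain $\tau_N$-charts $\Phi_j$ whose images contain a fixed ball. Let $g^j$ be the metric of $M_j$ in the chart $\Phi_j$.

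Let $x$ be regular and $s$ small. The flat chart at $(x,s)$ has small defect, and in it each of our averaged distance functions is within $o(s)$ of an affine function. For large $j$, the lifts are close to the same affine functions in the flat charts of $M_j$ built from the same map $\sigma$. By Lemma~\ref{lem:concave}(b), their differentials are close as well. Hence $g^j\to g$ and $\p f^j\to\p f$ continuously on $\Reg$.

The bound in Corollary~\ref{cor:local} is uniform in $j$. As in the proof of Theorem~\ref{thm:tensor}(d), choose $s_j\to0$ so that the smoothing $g_j=(g^j)_{s_j}$ and its curvature are uniformly $1/j$-close to $g^j$ and to the curvature of $M_j$. Then $(g_j)$ is admissible by Lemma~\ref{lem:adm}. We conclude by Lemmas~\ref{lem:unique} and \ref{lem:weights}.
\end{proof}

\subsection{Volume of small balls}
We first show that $\mm$ controls the flatness of balls at every scale.

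\begin{lemma}\label{lem:reverse}
There is $\ep_1>0$ such that, if $\ep_r(p)\leq\ep_1$, then $B(p,30r)\subset X^\circ$ and
$$\beta(p,r)\leq Cr^{2-N}\mm(B(p,30r))+Cr^2+\tfrac12\Lambda^{-2}\beta(p,\Lambda r).$$
\end{lemma}
\begin{proof}
Take the flat chart constructed in Lemma~\ref{lem:flat}, with defect $\ep=C\ep_r(p)$. It gives the inclusion. Put $M=r^{2-N}\mm(B(p,30r))$ and rescale so that $r=1$. By Proposition~\ref{prop:linear}(b), with $\eta$ and then $\ep_1$ small, it suffices to prove that
\begin{equation}\label{goal}
|L\tilde h|\leq C(M+\ep^2)\qquad\text{on }B(0,5).
\end{equation}

In the flat chart, $u_m=d_{p_m}^2/2$ is the polynomial $|x-a_m|^2/2$, and it is $(1+C\ep)$-concave. As $\Lambda$ is large, the functions $u_m/|a_m|$ are the components of a $C\ep$-chart. Let $g_s$ be the smoothing of Proposition~\ref{prop:smooth} for this chart, with $s\to0$ along our fixed sequence, and write it in the flat coordinates. Then $g_s-g_0=O(\ep)$. Also $g_s\to g$ a.e., since the metric in a distance chart is continuous on a set of full measure \cite{OS}. The smoothing leaves $u_m$ unchanged, so
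$$E^m:=(1+C\ep)g_s-\hes u_m=\sum_i(x-a_m)^i\,\Gamma^i(g_s)+O(\ep),\qquad E^m\geq-b_sg_s .$$
The vectors $x-a_m$ form a uniformly nondegenerate basis. So the $\Gamma^i$ are combinations of the $E^m$ with bounded coefficients, up to $O(\ep)$.

The following bounds hold in the limit $s\to0$. We have $\int\chi\tr E^m\,dv_{g_s}=O(\ep)$ for a fixed cutoff $\chi$, by \eqref{trace} and comparison with $g_0$. Hence $|E^m|$ and $|\Gamma|$ have integral $O(\ep)$ on $B(0,20)$. The functions $|\Rm(g_s)|$ and $b_s(|\Gamma|+b_s)$ have integral $O(M)$ there. The argument for \eqref{Pbound} gives, with $E=\sum E^m$,
$$|P|\leq C\la T(E),E\ra+C(\ep+b_s)(|\Gamma|+\ep+b_s).$$
By \eqref{bochner} with $u=f=\sum u_m$, and then by \eqref{gauss}, both $|P|$ and $|Lg_s|$ have integral $O(M+\ep)$ on $B(0,10)$.

Let $\varphi=\rho(x_0-\cdot)$ with $|x_0|<5$. In \eqref{null}, both terms carry the factor $g_s-g_0=O(\ep)$, so $\int\varphi P_{mn}=O(\ep M+\ep^2)$. Since $g_s^{mn}$ is constant up to $O(\ep)$, \eqref{gauss} gives $\int\varphi\,Lg_s=O(M+\ep^2)$. The left side tends to $L\tilde h(x_0)$, which proves \eqref{goal}.
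\end{proof}

\begin{thm}\label{thm:mm}
Let $X$ be an $N$-dimensional Alexandrov space without boundary, and let $v_N$ be the volume of the Euclidean unit ball. For every compact $K\subset X$ there is $C(K)$ such that, for all $r\leq1$,
$$\int_K\beta(x,r)\,d\Ha^N(x)+\int_K\Bigl|1-\frac{\Ha^N(B(x,r))}{v_Nr^N}\Bigr|\,d\Ha^N(x)\leq C(K)\,r^2 .$$
In particular, $X$ has locally finite mm-curvature.
\end{thm}
\begin{proof}
There are $\delta',t>0$ such that, for small $r$, any $x\in K$ with an $(N-1,\delta')$-strainer of size $tr$ has $\ep_r(x)\leq\ep_1$. Otherwise, a sequence of rescalings would converge to a space which splits off $\R^{N-1}$ and is not $\R^N$. But this limit has Euclidean volume growth, and it has no boundary by Perelman's stability theorem \cite{Kap}. So it is $\R^N$.

By (LN1), it follows that $\Ha^N(K\cap\{\ep_r>\ep_1\})\leq C(K)r^2$. On the rest of $K$, we integrate Lemma~\ref{lem:reverse}, using Fubini's theorem and Theorem~\ref{thm:global}. With $I(r)=r^{-2}\int_K\beta(\cdot,r)\,d\Ha^N$, we obtain $I(r)\leq C(K)+\frac12I(\Lambda r)$ for small $r$. Hence $I$ is bounded. Finally, the second integrand is at most $C\ep_r(x)$. This follows from Lemma~\ref{lem:flat} when $\ep_r(x)$ is small, and from Bishop's inequality otherwise.
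\end{proof}

\section*{Appendix: A divergence identity for the Christoffel symbols}

We prove \eqref{null} for a smooth metric $g$. For constant vectors $v,w$, consider the $1$-form $\theta_{vw}=\Gamma_v(w,\cdot)$, and put $h=g-g_0$. Then $\theta_{vw}+\theta_{wv}=d(h(v,w))$ and
$$d\theta_{vw}(a,b)=\tfrac12\bigl(\p_a\p_wg(v,b)-\p_a\p_vg(w,b)-\p_b\p_wg(v,a)+\p_b\p_vg(w,a)\bigr).$$
The last expression has the symmetries of a curvature tensor and equals $Lg(a,b)$ when $(v,w)=(a,b)$. So it is a component of $Lg$. Therefore
$$(\theta_{vw}+\theta_{wv})\wedge\theta_{v'w'}=d\bigl(h(v,w)\,\theta_{v'w'}\bigr)-h(v,w)\,d\theta_{v'w'}$$
has the form of the right side of \eqref{null}. Write $\equiv$ for equality modulo constant linear combinations of components of such forms. In a wedge product of two $\theta$'s, we may then replace $\theta_{vw}$ by $-\theta_{wv}$, and $\theta_{vv}$ by $0$.

Let $P_v(a,b)=(\Gamma_v\odot\Gamma_v)(a,b)=(\theta_{va}\wedge\theta_{vb})(a,b)$. Since each $\Gamma_v$ is symmetric, expanding both sides shows that
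$$(\theta_{av}\wedge\theta_{vb})(a,b)=(\theta_{aa}\wedge\theta_{vb})(v,b)+(\theta_{ab}\wedge\theta_{vb})(a,v).$$
Hence
$$P_v(a,b)\equiv-(\theta_{av}\wedge\theta_{vb})(a,b)\equiv-(\theta_{ab}\wedge\theta_{vb})(a,v)\equiv-(\theta_{ba}\wedge\theta_{bv})(a,v)=-P_b(a,v).$$
Also $P_v(a,b)=P_v(b,a)$. Applying the rule three times,
$$P_v(a,b)\equiv-P_b(v,a)\equiv P_a(b,v)\equiv-P_v(a,b).$$
Thus $P_v(a,b)\equiv0$, and polarizing in $v$ gives \eqref{null}.\qed

\end{document}
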